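# A counterexample to Katok's conjecture on entropy and homology of aspherical manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Katok conjectured that Shub's entropy inequality holds for every continuous self-map of a closed manifold covered by Euclidean space. We disprove this in every dimension $n\ge5$. We also give counterexamples of class $C^k$ for every finite $k$, which is optimal by Yomdin's theorem. The same construction disproves a conjecture of Hughes and Lück on $L^2$-torsion.

## 1. Introduction

Let $\operatorname{sp}(f_*)$ be the spectral radius of a self-map $f$ on real homology. Shub [Sh] asked when
$$h_{\rm top}(f)\ \ge\ \log \operatorname{sp}(f_*).\tag{EC}$$
In 1977 Katok [Ka] conjectured that (EC) holds for **every continuous** self-map of a closed manifold whose universal cover is homeomorphic to $\mathbb R^n$.

**Previous results.** Manning [Ma] proved the inequality on $H_1$ for all continuous maps, and Yomdin [Yo] proved (EC) for $C^\infty$ maps. Katok's conjecture was proved for tori by Misiurewicz and Przytycki [MiP]. Marzantowicz and Przytycki [MP1, MP2] proved it for nilmanifolds, and then for aspherical manifolds with virtually nilpotent fundamental group, including infra-nilmanifolds. They also asked whether (EC) holds on every aspherical manifold or finite aspherical complex [MP2].

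In the other direction, (EC) fails for a continuous map of $S^2$ [Sh]. OpenAI [OA] recently showed that it fails for a $C^1$ map of $S^1\times(S^2)^{q+1}$. In both examples the homological growth is carried by spheres. To my knowledge no aspherical counterexample was known.

**New results.** Put $\lambda=(3+\sqrt5)/2$.

**Theorem A.**

1. There are a finite aspherical 2-complex $K$ and a homotopy equivalence $f:K\to K$ such that every forward orbit is finite, $h_{\rm top}(f)=0$, and $\lambda$ is an eigenvalue of $f_*$ on $H_2$.
2. For every $n\ge4$, some closed aspherical smooth $n$-manifold has a continuous self-map with these three properties. For $n\ge5$ its universal cover is diffeomorphic to $\mathbb R^n$.

**Theorem B.** There is a closed smooth manifold $M$, with universal cover diffeomorphic to Euclidean space, such that for every finite $k$ some $C^k$ self-map of $M$ has zero entropy and has eigenvalue $\lambda$ on $H_2(M;\mathbb R)$.

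Thus Katok's conjecture is false, and both questions of [MP2] have a negative answer. By Manning's and Yomdin's theorems, $H_2$ cannot be replaced by $H_1$, nor $k$ by $\infty$. Our maps of manifolds are not invertible, and we do not settle the case of homeomorphisms.

Hughes and Lück [HL, §1] conjectured that a subexponentially growing automorphism of a det-finite group has zero $L^2$-torsion. They proved this for polynomially growing automorphisms of several classes of groups. Sofic groups with a finite classifying space are det-finite, so the next theorem disproves their conjecture.

**Theorem C.** The group $G=\pi_1K$ of Theorem A is sofic, and it has an automorphism $\Phi$ of at most linear growth with $\rho^{(2)}(\Phi)=\log\lambda\neq0$.

**The idea.** Our construction has a parallel in Dugardein's treatment of periodic points on infra-nilmanifolds [Du]. He replaces a map by an affine model and separates two regimes. If no eigenvalue is a root of unity, each periodic class is a single essential point. A root of unity produces connected inessential classes of positive dimension, which the Nielsen numbers do not see.

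Analogues of these two regimes appear here. We embed a space $F$, carrying a hyperbolic map $g$, in a complex $A$ made of tori. On $A$ the map $g$ extends, up to homotopy, to a map whose recurrent dynamics consists only of translations of tori. Coning off $F$ then merges all periodic classes of $g$ into one point. The main step is to show that the resulting complex is aspherical.

Several ideas are borrowed. The dynamics on the cone is that of Shub's example. The groups are graph-wreath products [KM] with a height function in the style of Bestvina and Brady [BB]. Theorem B uses a variant of the clock-and-register device of [OA].

**Standard tools.** Write $\mathbb T=\mathbb R/\mathbb Z$. Homology has real coefficients.

* **(S1)** For a flag complex $J$, the Salvetti complex $\mathbb T^J=\bigcup_{\sigma\in J}\mathbb T^\sigma$ is aspherical [CD]. Its fundamental group $A_J$ is generated by the vertices, subject to the relations that adjacent vertices commute. The tori $\mathbb T^\sigma$ are $\pi_1$-injective. The case of infinite $J$ follows by passing to finite full subcomplexes.
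* **(S2)** A compact aspherical smooth manifold with boundary is a retract of a closed aspherical smooth manifold of the same dimension (Davis's reflection trick [Da]).
* **(S3)** If $M$ is a closed aspherical smooth manifold, $j\ge1$ and $\dim M+j\ge5$, then $\widetilde M\times\mathbb R^j$ is diffeomorphic to Euclidean space [St].
* **(S4)** Topological entropy is the supremum of the entropies of ergodic measures. Every invariant probability measure is carried by recurrent points.

## 2. An aspherical mapping cone

Let $B=\begin{pmatrix}2&1\\1&1\end{pmatrix}$, whose eigenvalues are $\lambda^{\pm1}$. Let $(F,g)$ be one of the following.

* **Case R.** $F$ is a wedge of two circles $a,b$, and $g$ is the piecewise linear map $a\mapsto aab$, $b\mapsto ab$.
* **Case T.** $F=\mathbb T^2$ and $g=B$.

In both cases $g$ is a homotopy equivalence acting on $H_1(F)$ by $B$. Form the mapping torus
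$$L=F\times[0,1]/\big((y,1)\sim(gy,0)\big),\qquad \alpha:L\to\mathbb T,\quad\alpha[y,s]=s .$$
Triangulate $L$ so that $\alpha$ is affine on each simplex and $F=\alpha^{-1}(0)$ is a subcomplex. After a barycentric subdivision, $L$ is flag. Let $V$ be its vertex set.

Dividing barycentric coordinates by their maximum, we identify
$$L=\{x\in[0,1]^V:\ \operatorname{supp}x\text{ is a simplex},\ \max_v x_v=1\}.$$
For $x,x'$ in a common simplex, let $\delta(x,x')\in\mathbb R$ be the increment of $\alpha$ along a path from $x$ to $x'$ in that simplex. This is a continuous function of such pairs. Define
$$Y=\{(x,\theta)\in L\times\mathbb T^V:\ \theta_v=0\text{ whenever }x_v<1\},$$
$$\chi(x,\theta)=\alpha(x)+\sum_v\theta_v\in\mathbb T,\qquad A=\chi^{-1}(0).$$

In barycentric coordinates, $Y$ is a compact polyhedron and $\chi$ is piecewise linear. Hence $A$ is a compact polyhedron. The space $Y$ is the union of the pieces
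$$\mathbb T^\tau\times[0,1]^{\sigma\setminus\tau}\qquad(\emptyset\ne\tau\subset\sigma\in L),\tag{1}$$
on which $x_v=1$ for $v\in\tau$. Such a piece has dimension $|\sigma|$ and meets $A$ in codimension one. So $\dim A\le\dim L$.

Identify $L$ with $L\times\{0\}\subset Y$, so that $A\cap L=F$. Our complex is
$$K=A\cup_F CF,$$
where $CF$ is the cone on $F$. In Case R it has dimension 2.

Write $\alpha$ also for the map $(x,\theta)\mapsto\alpha(x)$ on $Y$. For $\beta\in\{\alpha,\chi\}$ we have an infinite cyclic cover
$$Y_\beta=\{(x,\theta,s)\in Y\times\mathbb R:\ \beta(x,\theta)=s \bmod 1\}.$$
Both covers contain $\widetilde L=\{(x,0,s):\alpha(x)=s \bmod 1\}$. The complex $\widetilde L$ is flag, because it covers a flag complex. It is also the bi-infinite mapping telescope of $g$, so $F\times\{0\}\hookrightarrow\widetilde L$ is a homotopy equivalence.

**Lemma 1.** The inclusion $A=A\times\{0\}\hookrightarrow Y_\chi$ is a homotopy equivalence.

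*Proof.* For $0<\mu\le1$ put
$$p_\mu(x)_v=\min\{(1+\mu)x_v,1\},\qquad q_\mu(x)_v=\frac{((1+\mu)x_v-1)^+}{\sum_w((1+\mu)x_w-1)^+}.$$
The denominator is at least $\mu$, so $q_\mu(x)$ is a probability vector. Set $H_0=\mathrm{id}$ and
$$H_\mu(x,\theta,s)=\Big(p_\mu x,\ \ \theta-\big(\mu s+\delta(x,p_\mu x)\big)q_\mu(x),\ \ (1-\mu)s\Big).$$
If $p_\mu(x)_v<1$, then $\theta_v=0$ and $q_\mu(x)_v=0$. The value of $\chi$ changes by $-\mu s$. Hence $H_\mu$ maps $Y_\chi$ to itself.

The homotopy is continuous at $\mu=0$, because $q_\mu$ is bounded and its coefficient tends to $0$ locally uniformly. Finally, $H_\mu(A)\subset A$ for all $\mu$, and $H_1(Y_\chi)\subset A$. ∎

**Proposition 2.** $K$ is aspherical.

*Proof.* Let $W=Y\cup_\alpha\mathbb T$ be obtained by collapsing $L\subset Y$ onto $\mathbb T$ through $\alpha$. It is a finite connected CW complex. Since $\alpha$ and $\chi$ agree on $L$, both induce maps $W\to\mathbb T$ that are the identity on $\mathbb T$. The corresponding connected covers are $W_\beta=Y_\beta\cup_{\widetilde L}\mathbb R$. Collapsing the line gives
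$$W_\beta\simeq Y_\beta/\widetilde L\simeq Y_\beta\cup C\widetilde L\qquad(\beta=\alpha,\chi).$$

By Lemma 1, the inclusion of pairs $(A,F)\to(Y_\chi,\widetilde L)$ is a homotopy equivalence on both terms. Therefore $K\simeq W_\chi$. Since $W_\chi$ and $W_\alpha$ have the same universal cover, it suffices to show that $W_\alpha$ is aspherical.

Let $P=\{(x,\theta)\in[0,1]\times\mathbb T: x=1\text{ or }\theta=0\}$, based at $(0,0)$. This is a circle with a whisker. Let $P^{\widetilde L}$ be the CW complex of families $(x_v,\theta_v)\in P$, indexed by the vertices of $\widetilde L$, such that $\{v:x_v>0\}$ is a simplex or is empty. It is the union of two subcomplexes.

* The subcomplex $\{\max x_v=1\}$ is $Y_\alpha$. Indeed, a point of $Y_\alpha$ is a point $(x,\theta)\in Y$ together with a lift of the simplex $\operatorname{supp}x$. We record its coordinates at the lifted vertices.
* The subcomplex $\{\theta=0\}$ is the cone $C\widetilde L$.

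They intersect in $\widetilde L$, so $P^{\widetilde L}=Y_\alpha\cup C\widetilde L$.

The projection $P\to\mathbb T$ is a based homotopy equivalence. Applying it, its inverse and the based homotopies in each coordinate gives $P^{\widetilde L}\simeq\mathbb T^{\widetilde L}$. Thus the map
$$W_\alpha\longrightarrow\mathbb T^{\widetilde L}\tag{2}$$
that records $\theta$ and collapses $\mathbb R$ is a homotopy equivalence. Now apply (S1). ∎

## 3. Self-maps of $K$

Call a pair of continuous maps $p:L\to L$ and $q:L\to\mathbb R^V$ *admissible* if:

* $\operatorname{supp}p(x)\subset\operatorname{supp}x$, and $p(x)_v=1$ whenever $x_v\ge\frac12$;
* $q(x)$ is a probability vector supported in $\{v:x_v>\frac12\}$.

Such a pair defines an *admissible map*
$$u:A\to A,\qquad u(x,\theta)=\Big(p(x),\ \theta+\big(1-\delta(x,p(x))\big)q(x)\Big).$$
Its image lies in $Y$ as in Lemma 1, and $\chi$ changes by $1=0\in\mathbb T$.

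**Lemma 3.** Every admissible map $u$ is a homotopy equivalence. Its restriction $u|_F$ is homotopic in $A$ to $g$. All eigenvalues of $u_*$ on $H_*(A)$ equal $1$.

*Proof.* Admissible pairs form a convex set, so all admissible maps are homotopic. We may therefore take $(p,q)=(p_1,q_1)$. Then
$$u(x,\theta)=H_1(x,\theta,-1).$$
This is the composite of the inclusion $A\to Y_\chi$, a deck transformation, and $H_1$. So it is a homotopy equivalence.

For $y\in F$, the path $s\mapsto([y,s],0,s-1)$ joins $(y,0,-1)$ to $(gy,0,0)$ in $Y_\chi$. Applying $H_1$ gives $u|_F\simeq H_1\circ g\simeq g$ in $A$.

For a simplex $\sigma$, let $A_\sigma=\{(x,\theta)\in A: x_v=1\text{ for all }v\in\sigma\}$. This is a $u$-invariant subpolyhedron. Pick $v\in\sigma$. The basis vector $e_v$ is zero in $\mathbb T^V$, so on $A_\sigma$ we have
$$u(x,\theta)=\Big(p_1x,\ \theta-\delta(x,p_1x)\,q_1(x)+\big(q_1(x)-e_v\big)\Big).$$
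The vector $q_1(x)-e_v$ has coordinate sum $0$, and it is supported where $p_1x$ equals $1$. Shrinking it to zero is therefore a homotopy within $A_\sigma$ from $u$ to $H_1$. Each $H_\mu$ preserves $A_\sigma$, so $u|_{A_\sigma}\simeq\mathrm{id}$.

An intersection of sets $A_\sigma$ is again such a set or is empty. By the Mayer–Vietoris sequence and induction on the number of sets, $u_*$ has only the eigenvalue $1$ on any union of them. The space $A$ is such a union. ∎

Write points of $CF$ as $ry$, with $y\in F$ and $0\le r\le9$. The apex is $r=0$, and $9y$ is identified with $y\in A$. We put $r=9$ on all of $A$. Call $f:K\to K$ *standard* if:

* $f|_A$ is an admissible map $u$;
* for $r\le5$ we have $f(ry)=\rho_0(r)\,g(y)$, where $\rho_0:[0,5]\to[0,9]$ is continuous, $\rho_0(0)=0$ and $\rho_0(5)=9$;
* on $5\le r\le9$, $f$ is a homotopy in $A$ from $g$ to $u|_F$, with $f(ry)=u(y)$ for $r\ge8$.

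By Lemma 3 such a map exists for every $u$ and $\rho_0$. It is a homotopy equivalence, since it is the map of mapping cones induced by the homotopy equivalences $u$ and $g$.

**Lemma 4.** Every standard map has eigenvalue $\lambda$ on $H_2(K)$.

*Proof.* On $K/A=\Sigma F$ the induced map is homotopic to $\Sigma g$. Consider the equivariant exact sequence
$$H_2(K)\to H_2(K,A)\cong H_1(F)\to H_1(A).$$
By Lemma 3, a $\lambda$-eigenvector in $H_1(F)$ maps to zero in $H_1(A)$. It therefore lies in the image of $H_2(K)$. So $\lambda$ is an eigenvalue on a quotient of $H_2(K)$, and hence on $H_2(K)$. ∎

## 4. Proof of Theorem A

Take Case R, with $(p,q)=(p_1,q_1)$ and $\rho_0(r)=9r/5$.

The apex is fixed, and every other point enters $A$ after finitely many steps. On $A$ each coordinate evolves by $x_v\mapsto\min\{2x_v,1\}$. After finitely many further steps, $x$ is the indicator vector $\mathbf 1_\sigma$ of a simplex. Over this point $u$ is the translation by $\mathbf 1_\sigma/|\sigma|$, which has order $|\sigma|\le3$.

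Thus every orbit is finite, and $f^6$ fixes every recurrent point. By (S4), $h_{\rm top}(f)=0$. Proposition 2 and Lemma 4 complete part 1.

For part 2, map the vertices of a triangulation of $K$ generically to $\mathbb R^4$ and extend linearly. The only singularities are finitely many transverse double points between interiors of disjoint triangles. Remove each one by a blow-up. That is, replace a small ball by a punctured $\mathbb{CP}^2$, in which the Hopf link bounds two disjoint discs.

This embeds $K$ in a PL 4-manifold. A regular neighbourhood of $K$ deformation retracts to $K$, and it is smoothable, as are all PL 4-manifolds. By (S2), $K$ is a retract of a closed aspherical smooth 4-manifold $M_0$.

Let $M=M_0\times\mathbb T^{n-4}$, and let $\pi:M\to K$ be a retraction. The map $f\circ\pi:M\to M$ has image in $K$ and equals $f$ there. So its orbits are finite and its entropy is zero. The space $H_2(K)$ is an invariant subspace of $H_2(M)$, so $\lambda$ is an eigenvalue. For $n\ge5$, (S3) identifies the universal cover. ∎

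**Remark (periodic point classes).** Multiply the coordinates of $q_1$ by positive, rationally independent weights and renormalise. The translation over $\mathbf 1_\sigma$ then has no periodic points when $|\sigma|\ge2$. The resulting standard map has exactly $|V|+1$ periodic points. So its Nielsen and Nielsen–Jiang numbers satisfy
$$N(f^n)\le NF_n(f)\le|V|+1,$$
while its Lefschetz numbers are $\lambda^n+\lambda^{-n}$ plus a constant. On an infra-nilmanifold, $N(f^n)$ is always at least the absolute value of the Lefschetz number (see [Du, §2]).

## 5. Proof of Theorem B

Take Case T and fix a finite $k\ge1$. We smooth the dynamics on $A$, then the dynamics on the cone, and finally pass to a manifold.

### 5.1. The dynamics on $A$

**Lemma 5.** There is a $C^\infty$ map $\hat u$, defined near $A$ in $\mathbb R^V\times\mathbb T^V$ and with image in $A$, such that $\hat u|_A$ is admissible and has zero entropy.

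*Proof.* Choose smooth nondecreasing functions $\varphi,\omega:\mathbb R\to[0,1]$, where $\varphi$ rises from $0$ to $1$ on $[\frac14,\frac12]$ and $\omega$ does so on $[\frac12,\frac34]$. For $x$ near $L$ put
$$p(x)_v=\varphi(x_v),\qquad q(x)_v=\omega(x_v)\Big/\sum_w\omega(x_w).$$
Then $p(x)\in L$, and $(p,q)$ is admissible on $L$.

The map $\alpha\circ p$ is smooth. Indeed, locally $p$ takes values in the star of one vertex. On that star $\alpha(x)=\sum\alpha_wx_w/\sum x_w \bmod 1$, for real constants $\alpha_w$.

For $(x,\theta)$ near $A$, put $\theta'_v=\theta_v$ if $x_v>\frac34$, and $\theta'_v=\omega(x_v)\theta_v$ if $x_v<\frac78$. In the second case $\theta_v$ is close to $0$ and is read as a small real number. Then $(p(x),\theta')\in Y$, and $\theta'=\theta$ on $A$.

On $A$, the smooth circle-valued function $\chi(p(x),\theta')$ has the real lift $\delta(x,p(x))$. This extends to a smooth lift $d$ on a neighbourhood of $A$. Set
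$$\hat u(x,\theta)=\big(p(x),\ \theta'+(1-d)\,q(x)\big)\in A.$$

Since $\varphi$ is monotone, every $p$-orbit converges to a fixed point. Each ergodic measure of $\hat u|_A$ therefore lives over one fixed point of $p$. There $\hat u$ is a translation of a torus, so the entropy is zero. ∎

### 5.2. The dynamics on the cone

Following the idea of [OA], we add a clock and a register. The clock can stop only at the apex. If it is going to keep running, the register stores a future value of $y$ at a very small scale. This value is amplified linearly and then used to expel the orbit from the cone. Using the suspension flow lets us work with a single register.

Embed the smooth mapping torus $L$ in the unit sphere of some $\mathbb R^m$, and regard the points $ry$ with $r\le7$ as vectors. Let $\psi_s$ be the suspension flow on $L$, so that $\psi_1|_F=g$. Extend it to a smooth map $\psi:\mathbb R\times\mathbb R^m\to\mathbb R^m$.

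Choose the following smooth maps.

* $\rho:[0,\infty)\to[0,6]$, with $\rho=0$ on $[0,1]$ and $\rho=6$ on $[2,\infty)$.
* $e:[0,\infty)\to[0,1]$, with $e=0$ on $[0,\frac12]$ and $e=1$ on $[1,\infty)$.
* $\gamma:[0,\infty)\to[0,1]$, with $\gamma=1$ on $[0,2]$ and $\gamma=0$ on $[3,\infty)$.
* $b:\mathbb R/20\mathbb Z\to[0,1]$, vanishing exactly at $10$, equal to $1$ outside $(8,12)$, and with $t+b(t)\le10$ for $0\le t\le10$.
* $\beta_1,\beta_2:\mathbb R/20\mathbb Z\to[0,1]$, supported in $(0,3)$ and $(14,17)$, and equal to $1$ on $[1,2]$ and $[15,16]$, respectively.
* $S:\mathbb R^m\to D$, where $D$ is the closed ball of radius $2$. We take $S(w)=s(|w|)\,w/|w|$ with $s$ nondecreasing, and $S(w)=w$ for $|w|\le1$.
* $Q:\mathbb R^m\to\{ry: y\in F,\ r\le6\}$, with $Q(ry)=\rho(r)y$ for $y\in F$ and $r\ge0$.

To construct $Q(z)$, take the tubular projection of $z/|z|$ to $F$. Multiply it by $\rho(|z|)$ and by a bump function of $z/|z|$ that equals $1$ on $F$ and is supported in the tubular neighbourhood.

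Let $f_0$ be the standard map with $u=\hat u|_A$, with $\rho_0=\rho\circ\rho$ on $[0,4]$, and with $\rho_0(r)=3r-6$ on $[4,5]$.

On $\mathbb R\times[0,\infty)$ define
$$\Theta(t,r)=\big(t+b(t)+(1-b(t))e(r),\ \rho(\rho(r))\big),$$
and let $T_n$ be the first coordinate of $\Theta^n$. The steps of the clock $t$ lie in $[0,1]$, and they equal $1$ when $t\in[12,28]$.

Call $(t,r)$, with $0<t<3$, *passing* if $T_n(t,r)>12$ for some $n$. This is an open condition. It implies $r>\frac12$, since otherwise the clock never exceeds $10$. At a passing point put
$$\tau(t,r)=n+17-T_n(t,r)\qquad\text{for any $n$ with }12<T_n(t,r)<28.$$
This does not depend on $n$, and it is smooth. For a constant $\Lambda>1$ and $0<t<3$, define
$$\Pi(t,ry)=\gamma(r)\,\Lambda^{-\tau(t,r)}\,\psi_{\tau(t,r)}(y)$$
at passing points. Put $\Pi=0$ at all other points, including those of $A$.

**Lemma 6.** For large $\Lambda$, the function $\Pi$ is $C^k$ in $(t,r,y)$.

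*Proof.* Near a passing point choose $n$ with $12<T_n<14$. There
$$\Pi=\Lambda^{-n}\,\gamma(r)\,\Lambda^{T_n-17}\,\psi_{17-T_n}(g^ny).$$
The maps $\Theta$ and $g$ have bounded derivatives of each order. By the chain rule, the derivatives of $\Theta^n$ and $g^n$ of orders $1,\dots,k$ grow at most exponentially in $n$. So $\Pi$ and its derivatives up to order $k$ are bounded by $C_\Lambda(C/\Lambda)^n$, where $C$ is independent of $\Lambda$ and both constants are independent of $n$. Take $\Lambda>C$.

If passing points converge to a non-passing point, then $n\to\infty$. Otherwise the limit would satisfy $T_{n+1}\ge13$ for some $n$. Hence $\Pi$ and its derivatives up to order $k$ tend to $0$ at the boundary of the passing set. By the mean value theorem, the extension by zero is $C^k$. ∎

Let
$$X=K\times(\mathbb R/20\mathbb Z)\times D,\qquad Z=A\times(\mathbb R/20\mathbb Z)\times D.$$
Represent $t$ in $[0,20)$ and put $\kappa=\beta_2(t)\gamma(r)$. Define $f_1(z,t,w)=(z',t',w')$ by
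$$
\begin{aligned}
t'&=t+b(t)+(1-b(t))e(r),\\
w'&=S\Big(\Lambda\big[(1-\beta_1(t))\,w+\beta_1(t)\,\Pi(t,z)\big]\Big),\\
z'&=\begin{cases}Q\big((1-\kappa)\,\rho(r)\,g(y)+6\kappa\,\psi_{t-16}(\Lambda^{17-t}w)\big),& z=ry,\ r\le4,\\ f_0(z),& r\ge4.\end{cases}
\end{aligned}
$$
When $\kappa=0$ we have $z'=f_0(z)$. In particular the two formulas agree at $r=4$, and $f_1$ is continuous.

**Lemma 7.** The map $f_1$ has zero entropy and has eigenvalue $\lambda$ on $H_2(X)$.

*Proof.* Scaling $\kappa$ to zero shows that $\mathrm{pr}_K\circ f_1\simeq f_0\circ\mathrm{pr}_K$. Since $\mathrm{pr}_K$ is onto in homology, Lemma 4 gives the eigenvalue.

Suppose that $r\ge4$, or that $r\ge2$ and $\beta_2(t)=0$. Then the next point has $r\ge6$, and the one after it lies in the invariant set $Z$.

Now consider an orbit $(z_n,t_n,w_n)$ that never enters $Z$, and lift its clock to $\mathbb R$. Its radii satisfy $r_n<4$ always, and $r_n<2$ whenever $\beta_2(t_n)=0$.

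*The clock is bounded.* Suppose not. After shifting the lift by a multiple of $20$, there are times $i<j$ with $t_i\in[1,2]$ and $t_j\in[15,16]$. From time $i$ until the clock exceeds $14$, the pair $(t_n,r_n)$ follows $\Theta$. So $(t_n,r_n)$ is passing for every $n\ge i$ with $t_n<3$. Write $z_i=r_iy_i$ and put
$$y_n=g^{n-i}y_i,\qquad \tau_n=\tau(t_i,r_i)-(n-i),\qquad \ell=\psi_{\tau_n}(y_n).$$
The unit vector $\ell$ does not depend on $n$. For $n\le j$ with $t_n>12$ we have $\tau_n=17-t_n$. In particular $\tau_n\ge1$ for $i\le n\le j$.

If $i\le n\le j$ and $\beta_1(t_n)>0$, then $z_n=r_ny_n$ and $\Pi(t_n,z_n)=\Lambda^{-\tau_n}\ell$. Since $\beta_1(t_i)=1$ and $S$ is the identity on the unit ball, induction gives
$$w_n=\Lambda^{-\tau_n}\ell\qquad(i<n\le j).$$
Consequently, whenever $i<n\le j$ and $\beta_2(t_n)>0$,
$$\psi_{t_n-16}(\Lambda^{17-t_n}w_n)=\psi_{t_n-16}\,\psi_{17-t_n}(y_n)=y_{n+1}.$$
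A second induction now gives $z_n=r_ny_n$ for $i\le n\le j$, where $r_n$ may be zero.

At time $j$ the argument of $Q$ is therefore
$$\big[(1-\gamma(r_j))\rho(r_j)+6\gamma(r_j)\big]y_{j+1}=6y_{j+1},$$
because $\gamma=1$ on $[0,2]$ and $\rho=6$ on $[2,\infty)$. So $r_{j+1}=6$, a contradiction.

*Entropy.* Since the clock is bounded, its steps tend to $0$. Thus $t_n\to10 \bmod 20$ and $e(r_n)\to0$. For large $n$ we then have $r_n<1$ and $\kappa=0$, so $z_{n+1}$ is the apex. Hence every recurrent point lies in $Z$ or in $\{\text{apex}\}\times\{10\}\times D$.

On the second set the map is $w\mapsto S(\Lambda w)$. It is monotone on each ray, so its recurrent points are fixed.

On $Z$ we have $t'=t+1$ and $\Pi=0$. The register becomes $0$ once $t$ visits $[1,2]$, and it stays $0$. What remains is the product of $\hat u|_A$ with a rotation. By Lemma 5 and (S4), $h_{\rm top}(f_1)=0$. ∎

### 5.3. Passing to a manifold

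Embed $\mathbb R^V\times\mathbb T^V$ as a closed smooth submanifold of some $\mathbb R^l$, and extend $\hat u$ by a tubular projection. For $y\in F$, write $y_A\in\mathbb R^l$ for $y$ regarded as a point of $A$. Embed $K$ in $\mathbb R^l\times\mathbb R^m\times\mathbb R$ by
$$ry\mapsto(0,ry,0)\ \ (r\le7),\qquad ry\mapsto(y_A,(9-r)y,1)\ \ (r\ge8),\qquad a\mapsto(a,0,1)\ \ (a\in A),$$
interpolating linearly for $7\le r\le8$. Adding the clock and register coordinates embeds $X$ in a smooth manifold $\Omega$.

On $\{r>8\}$, the formulas for $f_1$ extend smoothly to an ambient neighbourhood, with values in $Z$, by applying $\hat u$ to the $\mathbb R^l$ coordinate. On $\{r<4\}$, they extend to a $C^k$ map with values in $X$, by taking $r=|z|$ and letting $y$ be the tubular projection of $z/|z|$. There is no singularity at the apex, because the formulas do not depend on $z$ when $r\le\frac12$. We obtain:

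$(*)$ There are an open set $O\supset Z$ and a $C^k$ map $\hat f$ on $O$, with values in $X$, that agrees with $f_1$ on $O\cap X$. It maps some open neighbourhood $O_1\subset O$ of $Z$ into $Z$. Moreover $f_1^2(X\setminus O)\subset Z$.

The space $X$ is homeomorphic to a compact aspherical polyhedron. Applying (S2) to a Euclidean regular neighbourhood of that polyhedron, we make $X$ a retract of a closed aspherical smooth manifold. Let $M$ be the product of this manifold with a torus of positive dimension, chosen so that $\dim M>2\dim\Omega$. By (S3), its universal cover is diffeomorphic to Euclidean space. Note that $M$ does not depend on $k$.

A neighbourhood $U$ of $X$ in $\Omega$ retracts to $X$. By Whitney's theorem, after shrinking $U$, the composite $U\to X\to M$ is homotopic to a smooth embedding. Use this embedding to regard $X\subset U\subset M$.

We then have a map $M\to X$ whose restriction to $X$ is homotopic to the identity. Since $X$ is an ANR, Borsuk's homotopy extension theorem gives a retraction $\pi:M\to X$. Composing $\hat f$ with a tubular projection onto $U$, we may assume that $(*)$ holds with $O$ and $O_1$ open in $M$.

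Choose open subsets $B_1,B_2$ of $X$ with $Z\subset B_1$, $\overline{B_1}\subset B_2$ and $\overline{B_2}\subset O_1$. Put
$$E=\overline{B_2}\cup\big(X\setminus f_1^{-2}(B_1)\big).$$
By $(*)$, this is a compact subset of $O\cap X$.

Approximate $\pi$ uniformly by a smooth map $\pi':M\to M$ with $\pi'|_X=\mathrm{id}$. This is possible because $\pi$ is close to the identity near $X$. On a fixed neighbourhood of $\pi^{-1}(E)$, the map $\hat f\circ\pi'$ is then defined, $C^k$, and close to $f_1\circ\pi$. Patch it with a smooth approximation of $f_1\circ\pi$. This gives a $C^k$ map $h:M\to M$, as close to $f_1\circ\pi$ as we wish, with $h=\hat f\circ\pi'$ on $\pi^{-1}(E)$.

For close enough approximations, $h$ is homotopic to $f_1\circ\pi$, so it has eigenvalue $\lambda$ on $H_2(M)$. In addition:

1. If $\pi(\xi)\in E$, then $h(\xi)\in X$. Also $h=f_1$ on $E$.
2. If $\pi(\xi)\in\overline{B_2}$, then $\pi'(\xi)\in O_1$, so $h(\xi)\in Z$.
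3. If $\pi(\xi)\notin E$, then $h^2(\xi)$ is close to $f_1^2(\pi\xi)\in B_1$, so $\pi(h^2\xi)\in B_2$.

An orbit that leaves $\pi^{-1}(E)$ enters the invariant set $Z\subset E$, by 3 and 2. Any other orbit lies in $E$ after one step, by 1. So every $h$-invariant measure is carried by $E$, where $h=f_1$. Lemma 7 and (S4) give $h_{\rm top}(h)=0$. ∎

## 6. Proof of Theorem C

Take Case R. Let $\Gamma=\pi_1W$, where $W$ is the finite aspherical complex from Proposition 2. Let $t\in\Gamma$ be the class of the circle $\mathbb T\subset W$. The equivalence (2) commutes with deck transformations, so
$$\Gamma=A_{\widetilde L}\rtimes\langle t\rangle ,$$
where $t$ permutes the vertex generators by the deck transformation of $\widetilde L$.

The homomorphism $\chi_*:\Gamma\to\mathbb Z$ sends $t$ and every vertex generator to $1$. Its kernel is $\pi_1W_\chi\cong G$. Fix a vertex $o$ of $\widetilde L$, and let $\Phi\in\operatorname{Aut}(G)$ be conjugation by $o$. Then $\Gamma=G\rtimes_\Phi\mathbb Z$.

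**Growth.** If $v=v_0,\dots,v_j=w$ is an edge path in $\widetilde L$, then, as in [DL],
$$v^nw^{-n}=(v_0v_1^{-1})^n\cdots(v_{j-1}v_j^{-1})^n.$$
Since $\widetilde L$ is connected, $v^nw^{-n}$ has length $O(n)$ in $G$ for any two fixed vertices $v,w$.

The elements $vt^{-1}$ generate $G$, because conjugation by $t$ permutes them and together with $t$ they generate $\Gamma$. With $v'=tvt^{-1}$ we have
$$\Phi^n(vt^{-1})=(o^nv^{-n})\,(vt^{-1})\,(v'^{\,n}o^{-n}).$$
So every element of $G$ grows at most linearly under $\Phi$.

**Torsion.** The group $A_{\widetilde L}$ is a directed union of residually finite groups, and so it is sofic. Hence $\Gamma$ and $G$ are sofic and satisfy the Determinant Conjecture [ES]. In this situation $\rho^{(2)}(\Phi)=\rho^{(2)}(\Gamma)$ [HL, §1].

For a space mapping to $W$, let $\rho^{(2)}$ denote the $L^2$-torsion of its induced $\Gamma$-cover. We use homotopy invariance and the sum, product and induction formulas [Lü, Theorem 3.93].

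Order the pieces (1) by $|\sigma\setminus\tau|$. Then $Y$ is built by attaching copies of $\mathbb T^\tau\times D^j$ along $\mathbb T^\tau\times S^{j-1}$, with $\tau\neq\emptyset$. These tori are $\pi_1$-injective in $W$, by (2) and (S1). The universal cover of a torus of positive dimension is $L^2$-acyclic and has zero torsion. Hence the cover of $Y$ is $L^2$-acyclic and $\rho^{(2)}(Y)=0$. The same holds for $\mathbb T\subset W$.

The $\Gamma$-cover of $L$ is induced from the $\mathbb Z$-cover $\widetilde L$. Use the cell structure of the mapping torus with one vertex, three edges and two faces. Over $R=\mathbb Z[t^{\pm1}]$, its chain complex is the direct sum of
$$R\xrightarrow{\,t-1\,}R\quad\text{in degrees }1,0,\qquad R^2\xrightarrow{\,I-tB\,}R^2\quad\text{in degrees }2,1.$$
It is $L^2$-acyclic. The two Fuglede–Kadison determinants are the Mahler measures of $t-1$ and $1-3t+t^2$, namely $1$ and $\lambda$. With the convention $\rho^{(2)}=-\sum_j(-1)^j\log\det\partial_j$, this gives $\rho^{(2)}(L)=-\log\lambda$.

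The sum formula for $W=Y\cup_L\mathbb T$ now yields
$$\rho^{(2)}(\Phi)=\rho^{(2)}(Y)+\rho^{(2)}(\mathbb T)-\rho^{(2)}(L)=\log\lambda .\qquad∎$$
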